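# Tight Bounds for Truthful-in-Expectation Combinatorial Auctions with Submodular Valuations

Claude

*Autonomous unpublished manuscript*

**Abstract**

We determine, up to polylogarithmic factors, the best approximation ratio of a truthful-in-expectation mechanism for combinatorial auctions with submodular valuations that makes polynomially many value queries in expectation. With $n$ bidders and $m$ items, this ratio is

$$\min\left\{n^{3-2\sqrt2},\ m^{(2-\sqrt2)/4}\right\}.$$

In terms of $m$ alone it is $m^{0.146\ldots}$. Previously it was known only to lie between $m^c$, for an unspecified small constant $c>0$, and $O(\sqrt{m/\log m})$. We improve both bounds, and the results are tight for superpolynomial query budgets as well. In particular, Dobzinski's $m^{\frac12-\epsilon}$ impossibility for universally truthful mechanisms does not extend to truthfulness in expectation.

We also show that $(2-\sqrt2)/4$ is the optimal exponent for flexible combinatorial public projects.

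# 1 Introduction

This paper answers the following question: how well can a mechanism approximate the welfare of submodular bidders using value queries, if it only has to be truthful in expectation?

A combinatorial auction divides a set $M$ of $m$ items among $n$ bidders. Bidder $i$ has a monotone submodular valuation $v_i$, and we seek disjoint bundles $S_1,\dots,S_n$ that maximize the welfare $\sum_i v_i(S_i)$. The mechanism learns about $v_i$ through *value queries*, each of which reveals the value of one bundle. Without incentives, polynomially many queries give a ratio of $\frac{e}{e-1}$ [19]. Lehmann, Lehmann and Nisan [15] asked whether a truthful mechanism can also achieve a constant ratio.

Dobzinski [2] showed that a *universally truthful* mechanism needs exponentially many value queries, even in expectation, to achieve a ratio of $m^{\frac12-\epsilon}$. That exponent is optimal [5], and for deterministic mechanisms the best ratio is now known to be $\Theta(\sqrt{m/\log m})$ [6, 17]. The stronger demand queries allow a universally truthful $O(\log\log m)$-approximation [18].

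The larger class of *truthful-in-expectation* mechanisms is much less understood. It contains an $\frac e{e-1}$-approximation for coverage valuations [10]. For general submodular valuations, Dughmi and Vondrák [11] ruled out a ratio of $m^c$ for some unspecified constant $c>0$. To our knowledge, this is the best previous lower bound, and no mechanism in this class was known to beat the deterministic ratio.

## 1.1 Previous Techniques: Hidden Bundles and Convex Rounding

The *direct hardness* approach of [2] fixes all bidders but one and hides that bidder's most profitable bundle from the queries. To handle lotteries, Dughmi and Vondrák [11] combine this approach with the symmetry gap technique [20]. They bisect the items repeatedly, hide each bisection, and gain a small constant factor at each level.

On the positive side, *convex rounding* [10] looks for a rounding of fractional allocations whose expected welfare is a concave function of the fractional allocation. Maximizing this function gives a truthful-in-expectation mechanism. There are two obstacles to using it here. The rounding of [10] is not concave for all submodular valuations. Moreover, value queries only estimate the expected welfare, and the known implementation with value queries is only approximately truthful [9].

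## 1.2 Our Results: Matching Bounds

Throughout the paper,

$$\gamma=3-2\sqrt2\approx0.1716,\qquad \kappa=\frac{\gamma}{1+\gamma}=\frac{2-\sqrt2}{4}\approx0.1464 .$$

**Theorem:** A truthful-in-expectation mechanism for combinatorial auctions with submodular bidders that makes at most $Q\ge m$ value queries in expectation has approximation ratio $\Omega\big(\min\{n^\gamma,(m/\log Q)^\kappa\}/\log^2 m\big)$.

Thus, for every constant $\epsilon>0$ and large $m$, a ratio of $m^{\kappa-\epsilon}$ requires $e^{m^{\epsilon}}$ queries. The proof keeps the level-by-level plan of [11], but replaces the bisections by a random walk with small steps on the weights of the items. Small steps can be hidden with almost no loss, and this gives the right exponent.

**Theorem:** For every integer $1\le s\le m$ there is a truthful-in-expectation mechanism for combinatorial auctions with submodular bidders that makes $\mathrm{poly}(n,m)\cdot m^s$ value queries in expectation and has approximation ratio $O\big(\min\{n^\gamma,(m/s)^\kappa\}\log^3m\big)$.

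For $n\le \mathrm{poly}(m)$, the two theorems match up to polylogarithmic factors for all budgets from a fixed polynomial up to $2^m$. For few bidders we also obtain a ratio of $n^{\gamma+o(1)}$ that does not depend on $m$.

The mechanisms are exactly truthful in expectation. Their main ingredient is a rounding that is convex for *every* submodular valuation. In it, one random shock moves the probabilities of all of a bidder's items up or down together. Averages of the multilinear extension over a common scaling also underlie the local search of Filmus and Ward [12], although they are not used there to obtain concavity.

### 1.2.1 Flexible Combinatorial Public Projects

In this problem one bundle of at most $k$ items is chosen for all the bidders. The power of truthfulness in expectation here was left open in [2], and [11] proved a lower bound of $m^c$.

**Theorem:** For flexible combinatorial public projects with submodular valuations, the best ratio of a truthful-in-expectation mechanism that makes polynomially many value queries in expectation is $m^{\kappa\pm o(1)}$, in the worst case over $k$.

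## 1.3 Open Questions

Like the randomized lower bound of [2], our results count queries in expectation and do not restrict computation. With exponentially small probability, our mechanisms read the entire input. We do not know whether exact truthfulness and the same ratio are possible with a polynomial bound on every run, and we make no claim about running time.

The lower bound of [11] also tolerates a small constant error in truthfulness, whereas ours is proved for exact truthfulness. The question of [2] on deterministic mechanisms with demand queries is not addressed here.

**Paper Organization**

Section 2 sets up the model. Section 3 proves the lower bound, Section 4 constructs the matching mechanism, and Section 5 treats public projects. Two technical proofs appear in the appendix.

# 2 Preliminaries

## 2.1 The Settings

A *valuation* is a non-decreasing submodular function $v:2^M\to\mathbb R_{\ge0}$ with $v(\emptyset)=0$. We assume $m\ge2$. In an auction, an *outcome* is a tuple of disjoint bundles. In a flexible public project, it is one bundle of size at most $k$, which every bidder receives. A mechanism has ratio $\alpha$ if on every profile its expected welfare is at least $1/\alpha$ times the optimum.

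We write $\chi_T(S)=|S\cap T|$ and $t_+=\max\{t,0\}$. The *multilinear extension* $F(x)$ of $v$ is the expected value of a bundle that contains each item $j$ independently with probability $x_j$. Its partial derivatives satisfy $0\le F_j\le v(\{j\})$ and $F_{jl}\le0$. Hence $F$ is concave along nonnegative directions, and $F(t\mathbf 1_O)\ge t\,v(O)$ for every bundle $O$ and $t\in[0,1]$.

## 2.2 Truthfulness

Fix bidder $i$ and the valuations $v_{-i}$ of the others. Let $S_v$ be the random bundle that $i$ receives on reporting $v$, and let $u(v)$ be the expectation of $v(S_v)$ minus the payment. The mechanism is *truthful in expectation* if, for all $i$, $v_{-i}$ and valuations $v,v'$,

$$u(v')\ \ge\ u(v)+\mathbb E\,[v'(S_v)-v(S_v)]. \tag{1}$$

In particular,

$$v\le v'+c\ \text{ on all feasible bundles}\quad\Longrightarrow\quad u(v)\le u(v')+c. \tag{2}$$

Our lower bounds assume nothing else about the payments.

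An allocation rule is *maximal in distributional range* (MIDR) [3] if it samples from a welfare-maximizing lottery in a fixed set of lotteries. A fixed mixture of MIDR rules is MIDR.

Every MIDR rule becomes truthful in expectation under VCG payments. Bidder $i$ pays the others' welfare in an independent run with $v_i$ replaced by $0$, minus their welfare in the actual run. This takes $n+1$ runs. Both the payments and the profits are nonnegative in expectation.

## 2.3 Tail Bounds

**Proposition 2.1 (Hoeffding)** *If $X_1,\dots,X_N$ are independent and $X_i$ lies in an interval of length $c_i$, then $\Pr[\sum_i(X_i-\mathbb EX_i)>t]\le\exp(-2t^2/\sum_ic_i^2)$ for all $t>0$.*

# 3 The Lower Bound: Combinatorial Auctions with Submodular Valuations

**Theorem 3.1** *Let $Q\ge m$, and suppose that $N=\min\{n,(m/\ln Q)^{1/(1+\gamma)}\}$ is at least $2$. Every truthful-in-expectation mechanism for combinatorial auctions with submodular valuations that makes at most $Q$ value queries in expectation has approximation ratio $\Omega(N^\gamma/\ln^2N)$.*

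The proof rests on a statement about one bidder. A bidder who wants a sparse random set profits little more than a bidder who has a tiny value for every item.

**Lemma 3.2 (Hidden Set)** *There is an absolute constant $C$ such that, for every integer $L\ge C$, there are numbers $p\in[e^{-L}/(10L^3),\frac12]$ and $0<\omega\le Ce^{-\gamma L}$ with the following property. Consider, in either setting, a truthful-in-expectation mechanism that makes at most $Q\ge m$ queries in expectation. Fix $i$ and $v_{-i}$, and let $T$ contain each item independently with probability $p$. Then*

$$\mathbb E_T\,u(\chi_T)\ \le\ u(\omega\chi_M)+\omega pm+CL^5\ln Q .$$

Section 3.1 shows that a small random change in the weights of the items barely raises the bidder's profit. Section 3.2 iterates this change to prove the lemma, and Section 3.3 derives the theorem.

We take $L$ sufficiently large and set

$$\theta=2-\sqrt2,\qquad \delta=\frac{\theta}{2L},\qquad K=\frac{12\ln Q}{\delta^4},\qquad z_0=K^{1/\theta}.$$

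Note that $\theta^2=2\gamma$ and $1+\frac1{1-\theta}=\frac2\theta$.

## 3.1 Hiding a Small Change of Weights

For a valuation $\psi$, let

$$[\psi](S)=\min_{A\subseteq S}\{\psi(A)+|S\setminus A|\}.$$

This classical operation caps all marginal values at $1$. For positive weights $w=(w_j)_{j\in M}$, write $w(A)=\sum_{j\in A}w_j$ and define

$$\psi_w(A)=(z_0+w(A))^\theta-K,\qquad v_w=[\psi_w].$$

The function $\psi_w$ is a valuation, because it is a concave increasing function of $w(A)$ and $\psi_w(\emptyset)=0$.

**Lemma 3.3 (One Step)** *There is a number $\beta=\frac{\delta^2}{2(1-\theta)}+O(\delta^3)$, depending only on $\delta$, with the following property. Fix positive weights $w$, draw independent uniform signs $\xi_j\in\{-1,1\}$, and let $w'_j=(1-\beta+\delta\xi_j)w_j$. Then*

$$\mathbb E_\xi\,u(v_{w'})\le u(v_w)+\beta K+1 .$$

We will construct a valuation $\tilde v$ that nearly dominates $v_{w'}$ but that queries cannot tell apart from $v_w$.

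**Claim 3.4** *If $\psi$ is a valuation, then so is $[\psi]$, and $[\psi](S)\le\min\{\psi(S),|S|\}$.*

**Proof:** The upper bound follows by taking $A=S$ and $A=\emptyset$. If $S\subseteq S'$ and $A'$ is a minimizer for $S'$, then $A'\cap S$ shows that $[\psi](S)\le[\psi](S')$.

For submodularity, let $A,A'$ be minimizers for arbitrary $S,S'$. Use $A\cup A'$ for $S\cup S'$ and $A\cap A'$ for $S\cap S'$. The cardinality terms have the same sum as before, and the $\psi$ terms have no larger sum. □

**Claim 3.5** *There are $\beta=\frac{\delta^2}{2(1-\theta)}+O(\delta^3)$ and a continuously differentiable function $h$ on $(0,\infty)^2$ such that:*

1. *$h(a,b)\ge a+b$, with equality whenever $a-b\le\delta^2(a+b)$.*
2. *$h(a,b)\ge(1-\beta+\delta)a+(1-\beta-\delta)b$.*
3. *Both partial derivatives of $h^\theta$ are nonnegative and non-increasing in each variable.*

**Proof:** Let $\lambda=(1-\theta)(1-2\delta)^2/(1+3\delta)^3$ and $\beta=\delta^3+\delta^2/(2\lambda)$. Put $x=\frac{a-b}{a+b}$ and

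$$g(x)=\max_{0\le d\le\delta}\Big\{1+d(x-\delta^2)-\frac{d^2}{2\lambda}\Big\},\qquad h(a,b)=(a+b)\,g(x).$$

The choice $d=0$ is optimal for $x\le\delta^2$, which gives the first property. The choice $d=\delta$ gives the second.

The derivative $g'(x)$ is $\lambda(x-\delta^2)$ clipped to $[0,\delta]$. Hence $g''=\lambda$ inside $I=[\delta^2,\delta^2+\delta/\lambda]$ and $g''=0$ outside $I$. Since $1/(1-\theta)<3$ and $\delta$ is small, we have $I\subseteq[0,3\delta]$, and $g\le1+3\delta$ on $I$. Differentiating,

$$h_a=g+(1-x)g'\ge1,\qquad h_b=g-(1+x)g'\ge1-2\delta,$$

$$h\,h_{aa}=(1-x)^2gg'',\qquad h\,h_{bb}=(1+x)^2gg'',\qquad h\,h_{ab}=-(1-x^2)gg''.$$

Each of the last three expressions is at most $\lambda(1+3\delta)^3=(1-\theta)(1-2\delta)^2$. Therefore, for $y,z\in\{a,b\}$,

$$(h^\theta)_{yz}=\theta h^{\theta-2}\big(h\,h_{yz}-(1-\theta)h_yh_z\big)\le0 .$$

This holds except on the two rays where $x$ is an endpoint of $I$. An axis-parallel line meets each ray at most once, and the first derivatives are continuous. The third property follows. □

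Let $A^+$ and $A^-$ be the items of $A$ with signs $+1$ and $-1$. Define

$$\tilde\psi(A)=h\Big(\frac{z_0}2+w(A^+),\ \frac{z_0}2+w(A^-)\Big)^\theta-K,\qquad\tilde v=[\tilde\psi].$$

By Claim 3.5, $\tilde\psi$ is a valuation and $\tilde\psi\ge\psi_w$. The second property and the concavity of $z^\theta$ give

$$\tilde\psi(A)+K\ \ge\ \big((1-\beta)z_0+w'(A)\big)^\theta\ \ge\ (z_0+w'(A))^\theta-\big(1-(1-\beta)^\theta\big)K .$$

Thus $\psi_{w'}\le\tilde\psi+\beta K$. The operation $[\cdot]$ preserves such inequalities, so

$$v_w\le\tilde v,\qquad v_{w'}\le\tilde v+\beta K. \tag{3}$$

**Claim 3.6** *For every fixed bundle $S$, $\Pr_\xi[\tilde v(S)\ne v_w(S)]\le Q^{-3}$.*

**Proof:** Let $A$ be a minimizer in the definition of $v_w(S)$, and let $z=z_0+w(A)$. Neither depends on $\xi$. Removing an item $j$ from $A$ does not lower the objective, so

$$1\ \ge\ z^\theta-(z-w_j)^\theta\ \ge\ \theta z^{\theta-1}w_j\ \ge\ \theta Kw_j/z .$$

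Hence $\sum_{j\in A}w_j^2\le z^2/(\theta K)$. By Hoeffding's inequality,

$$\Pr\Big[\sum_{j\in A}\xi_jw_j>\delta^2z\Big]\le e^{-\theta K\delta^4/2}\le Q^{-3}.$$

Outside this event $\tilde\psi(A)=\psi_w(A)$, so $\tilde v(S)\le v_w(S)$. The reverse inequality is in (3). □

**Proof of Lemma 3.3:** Run the mechanism on $v_w$, and list the bundles queried from bidder $i$ together with the bundle that $i$ receives. The list is independent of $\xi$ and has expected length at most $Q+1$. By Claim 3.6, $\tilde v$ agrees with $v_w$ on the whole list except with probability $(Q+1)/Q^3$.

When they agree, the run on $\tilde v$ with the same coins is identical, and $\tilde v(S_{\tilde v})=v_w(S_{\tilde v})$. In any case, the two values differ by at most $m\le Q$. By (1),

$$\mathbb E_\xi\,u(\tilde v)\le u(v_w)+\mathbb E[\tilde v(S_{\tilde v})-v_w(S_{\tilde v})]\le u(v_w)+\frac{Q+1}{Q^2}\le u(v_w)+1 .$$

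The lemma now follows from (2) and (3). □

## 3.2 The Random Walk

We now prove Lemma 3.2. Give all items the same weight $w_0$, to be chosen below, and apply Lemma 3.3 for $R=2L^3$ steps with fresh signs. Let $v^0$ and $v^R$ be the initial and final valuations. Since $R\beta=O(L)$ and $K=O(L^4\ln Q)$,

$$\mathbb E\,u(v^R)\le u(v^0)+O(L^5\ln Q). \tag{4}$$

Let $T$ be the set of items whose signs sum to exactly $2L^2$. Items belong to $T$ independently, each with probability $p=\binom{R}{L^3+L^2}2^{-R}\le\frac12$. We use the standard estimate

$$\binom R{(1+x)R/2}2^{-R}\ge\frac{1}{R+1}\exp\Big(-R\Big[\tfrac{1+x}2\ln(1+x)+\tfrac{1-x}2\ln(1-x)\Big]\Big).$$

The bracket is at most $x^2/2+x^4$. Taking $x=1/L$ gives $p\ge e^{-L}/(10L^3)$.

All items of $T$ end with the same weight $w_*$.

**Claim 3.7** *$(w_0/w_*)^\theta=O(e^{-\gamma L})$.*

**Proof:** We have $\ln(1-\beta\pm\delta)=\pm\delta-\beta-\delta^2/2+O(\delta^3)$. Also, $\beta+\delta^2/2=\delta^2/\theta+O(\delta^3)$ and $R\delta^3=O(1)$. Therefore

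$$\ln\frac{w_*}{w_0}=2L^2\delta-\frac{R\delta^2}{\theta}+O(1)=\frac{\theta L}{2}+O(1).$$

Multiply by $\theta$ and use $\theta^2=2\gamma$. □

Let $\omega=2(w_0/w_*)^\theta$ and $k_0=2pm$. Choose $w_0$ so that $w_*^\theta=k_0^{1-\theta}$.

**Claim 3.8** *$v^0\le\omega\chi_M+\omega pm$ and $\chi_T\le v^R+K+(|T|-k_0)_+$.*

**Proof:** For the first inequality,

$$v^0(S)\le(w_0|S|)^\theta=\tfrac\omega2\,k_0\,(|S|/k_0)^\theta\le\tfrac\omega2(k_0+|S|).$$

For the second, let $w$ be the final weights. Every bundle $A$ satisfies

$$\psi_w(A)+K\ge k_0\,(|A\cap T|/k_0)^\theta\ge\min\{|A\cap T|,k_0\}.$$

Adding $|S\setminus A|$ and minimizing over $A\subseteq S$ gives $v^R(S)+K\ge\min\{|S\cap T|,k_0\}$. □

Finally, $(|T|-2pm)_+\le(|T|-pm)^2/(4pm)$, so

$$\mathbb E(|T|-2pm)_+\le\tfrac14. \tag{5}$$

Apply (2) to both parts of Claim 3.8, and combine with (4) and (5). This proves Lemma 3.2. □

## 3.3 From Profit to Welfare

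We now prove Theorem 3.1. We may assume that $N$ is large, since every ratio is at least $1$. Let $L$ be the largest integer with $11L^8e^L\le N$, so that $e^L=\Omega(N/\ln^8N)$. Take $p$ and $\omega$ from Lemma 3.2, and let $r=\lceil1/p\rceil\le11L^3e^L\le n$.

Draw independent sets $T_1,\dots,T_r$ as in the lemma. Give bidder $i\le r$ the valuation

$$v_i=\tfrac12\chi_{T_i}+\omega\chi_M,$$

a variant of the polar additive valuations of [2]. The remaining bidders have the zero valuation. The expected optimum is at least $\frac12\mathbb E|\bigcup_iT_i|\ge\frac12(1-\frac1e)m\ge m/4$.

Let $S_i$ be the bundle of bidder $i\le r$. For fixed $v_{-i}$ and $T_i$, inequality (1) gives

$$u(\chi_{T_i})\ge u(v_i)+\tfrac12\mathbb E|S_i\cap T_i|-\omega\,\mathbb E|S_i|,$$

and (2) gives $u(v_i)\ge u(\omega\chi_M)$. Average over $T_i$, apply Lemma 3.2, and then average over $v_{-i}$. We obtain

$$\tfrac12\mathbb E|S_i\cap T_i|\le\omega\,\mathbb E|S_i|+\omega pm+CL^5\ln Q .$$

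The bundles are disjoint and $rp\le2$. Summing over $i$, the expected welfare is at most

$$4\omega m+CrL^5\ln Q\ \le\ 4Ce^{-\gamma L}m+CN\ln Q\ \le\ C\big(4e^{-\gamma L}+N^{-\gamma}\big)m .$$

The ratio is therefore $\Omega(e^{\gamma L})=\Omega(N^\gamma/\ln^{8\gamma}N)$. Since $8\gamma<2$, the theorem follows. □

# 4 A Matching Mechanism

**Theorem 4.1** *For combinatorial auctions with $n\ge2$ submodular bidders there are truthful-in-expectation mechanisms with the following guarantees.*

1. *For every integer $1\le s\le m$: ratio $O(\min\{n^\gamma,(m/s)^\kappa\}\log^3m)$, with $\mathrm{poly}(n,m)\cdot m^s$ value queries in expectation.*
2. *Ratio $n^\gamma e^{O(\sqrt{\log n})}$, with $\mathrm{poly}(n,m)$ value queries in expectation.*

The proof has three parts. Section 4.1 constructs the convex rounding. Section 4.2 turns a convex rounding into an exactly MIDR rule that uses only value queries. Section 4.3 assembles the mechanisms.

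## 4.1 Convex Rounding for All Submodular Valuations

A bidder with fractional shares $y_1,\dots,y_m$ will draw one shock $\tau$ and receive item $j$ with probability $x(y_j,\tau)$.

**Definition 4.2 (Rounding Curve)** *Let $\mu$ be a positive $C^1$ probability density on a half-line $(-\infty,\tau_0]$. Let $x:[0,1]\times(-\infty,\tau_0]\to[0,1]$ be $C^2$, with $x_\tau>0$, $x_y\ge0$, and with $x_y$ and $x_{yy}$ bounded. Put $J=\mu x_y^2/x_\tau$. The pair $(x,\mu)$ is a* rounding curve *if $J\to0$ as $\tau\to-\infty$ and*

$$\mu\,x_{yy}+J_\tau\le0 .$$

For a vector $y$, we write $x(y,\tau)$ for the vector $(x(y_j,\tau))_j$. Expectations over $\tau$ refer to $\mu$.

**Lemma 4.3 (Concavity)** *Let $(x,\mu)$ be a rounding curve and let $P\subseteq[0,1]^m$ be convex. Let $F$ be a polynomial that satisfies $F_j\ge0$ and $F_{jl}\le0$, for all $j$ and $l$, at every point $x(y,\tau)$ with $y\in P$. Then $G(y)=\mathbb E_\tau F(x(y,\tau))$ is concave on $P$.*

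**Proof:** A superscript $j$ denotes evaluation at $(y_j,\tau)$. Fix a direction $\xi$ and put $a_j=\xi_jx^j_y/x^j_\tau$. The second derivative of $G$ in this direction is

$$\int\mu\Big[\sum_{j,l}F_{jl}\,x^j_\tau x^l_\tau\,a_ja_l+\sum_jF_j\,x^j_{yy}\,\xi_j^2\Big]d\tau .$$

Since $F_{jl}\le0$ and $-a_ja_l\le(a_j^2+a_l^2)/2$, the double sum is at most

$$-\sum_ja_j^2x^j_\tau\sum_lF_{jl}x^l_\tau\ =\ -\sum_ja_j^2x_\tau^j\,\frac{d}{d\tau}F_j .$$

Now $\mu a_j^2x^j_\tau=\xi_j^2J^j$. We integrate by parts. The boundary term is $-\xi_j^2J^jF_j\le0$ at $\tau_0$, and it vanishes at $-\infty$. Thus the second derivative is at most

$$\sum_j\xi_j^2\int F_j\,\big(J^j_\tau+\mu x^j_{yy}\big)\,d\tau\ \le\ 0 .\qquad\square$$

**Lemma 4.4** *For every real $r\ge3$ there are rounding curves with the following properties.*

1. *$x_y\le6r$, $\ \mathbb E_\tau x(y,\tau)\le17(y+\frac1r)$, and $\ \mathbb E_\tau x(1,\tau)\ge r^{-\gamma}/(90\ln^2r)$.*
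2. *$x_y\le1$, $\ x(y,\tau)\le\frac12(y+\frac1r)$ for every $\tau$, and $\ \mathbb E_\tau x(1,\tau)\ge r^{-\gamma}e^{-O(\sqrt{\ln r})}$.*

Both curves are given through a parameter $\sigma$, with $y$ proportional to $Y(\sigma)$ and $x$ proportional to $H(\phi(\sigma,\tau))$. The chain rule shows that $\mu x_{yy}+J_\tau$ is a positive multiple of

$$2\frac{H''}{H'}(\phi)-\frac{Y''}{Y'}\cdot\frac1{\phi_\sigma}+\frac{\mu'}{\mu}\cdot\frac1{\phi_\tau}+\frac{\phi_{\sigma\sigma}}{\phi_\sigma^2}+\frac{2\phi_{\sigma\tau}}{\phi_\sigma\phi_\tau}-\frac{\phi_{\tau\tau}}{\phi_\tau^2}. \tag{6}$$

We construct the first curve here and the second in Section A.2.

**Proof of part 1:** Let $L=\ln r>1$ and $b=\sqrt2-1$, so that $b^2=\gamma$. Define

$$H(t)=\int_{-\infty}^te^{Lz_+^2/2+z}\,dz,\qquad Y(\sigma)=\int_0^\sigma e^{Lz^2+3z}\,dz .$$

Let $\mu(\tau)$ be proportional to $e^{\tau-L\tau_+^2}$ on $(-\infty,b]$. Its normalizing constant lies in $[1,2]$. For $\sigma\in[0,1]$, set

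$$y=\frac{Y(\sigma)}{Y(1)},\qquad x(y,\tau)=\frac{H(\sigma+\tau)}{5r}.$$

Here $\phi=\sigma+\tau$, so (6) equals $2L\big((\sigma+\tau)_+-\sigma-\tau_+\big)\le0$. The regularity conditions hold because $Y'\ge1$, and $J$ is a multiple of $\mu H'(\sigma+\tau)$, which tends to $0$.

We use two estimates:

$$H(t)\le H'(t)\quad\text{for all }t,\qquad H(t)\ge\frac{H'(t)}{Lt+1}\quad\text{for }t\ge0. \tag{7}$$

The first holds because $z_+^2$ is non-decreasing. The second holds because $H(0)=H'(0)=1$ and $H''\le(Lt+1)H'$ on $[0,t]$. In the same way, $Y'(\sigma)\le1+(2L+3)Y(\sigma)$. Also, $z^2\le z$ on $[0,1]$ gives $Y(1)\le e^3r/(L+3)$.

Since $\sigma+\tau\le\sqrt2$, we have $H'(\sigma+\tau)\le e^{\sqrt2}r\le5r$. Hence $x\le1$ and $x_y\le Y(1)\le6r$.

Next, $(\sigma+\tau)_+^2/2\le\sigma^2+\tau_+^2$, so

$$\mathbb E_\tau H(\sigma+\tau)\le e^{L\sigma^2+\sigma}\int_{-\infty}^be^{2\tau}d\tau\le2Y'(\sigma)\le2+4e^3ry .$$

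This gives $\mathbb E_\tau x(y,\tau)\le17(y+1/r)$.

Finally, take $\sigma=1$ and $\tau\in[b-\frac1{3L},b]$. On this interval $\tau\ge0$ and $\mu\ge r^{-\gamma}/2$. For $t=1+\tau$ we have $Lt^2/2+t\ge L-\sqrt2/3+1\ge L$. Thus $H(t)\ge r/(3L)$ by (7), and

$$\mathbb E_\tau x(1,\tau)\ge\frac1{3L}\cdot\frac{r^{-\gamma}}2\cdot\frac1{15L}.\qquad\square$$

## 4.2 The Implementation Lemma

Let $V=\sum_{i,j}v_i(\{j\})$. This number can be computed with $nm$ queries, and it bounds the welfare of every outcome. Lipschitz constants below refer to the $\ell_1$ norm, and a convex body is a compact convex set with nonempty interior.

**Lemma 4.5 (Implementation)** *Consider either setting. Let $P\subseteq[0,1]^d$ be a convex body. For each $y\in P$, let $\mathcal R(y)$ be a lottery over outcomes that depends measurably on $y$ and does not depend on the valuations. Suppose that for every profile the expected welfare $W(y)$ of $\mathcal R(y)$ is concave and $\Lambda V$-Lipschitz, where $\Lambda\ge1$. Then there is an MIDR rule with expected welfare at least $\frac13\max_PW$ that makes $\mathrm{poly}(n,m,d,\Lambda)$ value queries in expectation.*

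Instead of maximizing $W$, we sample $y$ with exponential weights. Such sampling maximizes welfare plus an entropy term, as used in [13, 8]. We pay the entropy term out as actual welfare, which makes the rule MIDR at every scale of values.

We need the following sampler. Samplers of this kind are known [14, 1], and Section A.1 proves the version stated here.

**Lemma 4.6** *Let $P\subseteq[0,1]^d$ be a convex body, and let $U:P\to[0,B]$ be concave and $\Lambda$-Lipschitz, with $B,\Lambda\ge1$. Suppose that an oracle, given $y$, returns an independent random number $\hat U(y)\in[0,B]$ with mean $U(y)$. Then one can sample from the density proportional to $e^U$, within total variation distance $\zeta$, using $\mathrm{poly}(d,B,\Lambda,\log\frac1\zeta)$ oracle calls in expectation.*

**Proof of Lemma 4.5:** Let $B=(4nmd)^2$ and $D=d\ln B+1$, so that $nm(D+2)\le B$. Let $U=BW/V$, or $U=0$ if $V=0$. Sampling from $\mathcal R(y)$ and making $n$ queries implements the oracle $\hat U(y)$.

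There is a fixed lottery $\pi_0$ with expected welfare $V/(nm)$. In an auction, it gives a uniformly random item to a uniformly random bidder. In a public project, it chooses a uniformly random singleton with probability $1/n$, and the empty set otherwise.

*The range.* Take densities with respect to the uniform probability measure on $P$, and write $\mathrm{KL}(\nu)=\mathbb E_\nu\ln\nu\ge0$. For each density $\nu$ with $\mathrm{KL}(\nu)\le D$, the range contains the lottery that does each of the following with probability $\frac13$:

- Draw $y$ from $\nu$ and use $\mathcal R(y)$.
- Use $\pi_0$ with probability $\frac{nm}B(D+1-\mathrm{KL}(\nu))$, and otherwise allocate nothing.
- Choose an outcome uniformly at random.

The first two branches contribute expected welfare

$$\frac V{3B}\big(\mathbb E_\nu U-\mathrm{KL}(\nu)+D+1\big),$$

and the third does not depend on $\nu$. Let $\nu_t=e^{tU}/Z_t$, where $Z_t$ is the normalizing constant. We have $\mathbb E_\nu U-\mathrm{KL}(\nu)=\ln Z_1-\mathbb E_\nu\ln(\nu/\nu_1)$. This is maximized by $\nu=\nu_1$, with value $\ln Z_1$.

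Let $y^*$ maximize $U$. By concavity, $U\ge U(y^*)-1$ on the set $y^*+(P-y^*)/B$, which has measure $B^{-d}$. Hence $\ln Z_1\ge U(y^*)-D$, and $\mathrm{KL}(\nu_1)=\mathbb E_{\nu_1}U-\ln Z_1\le D$. So $\nu_1$ defines a lottery $\pi$ in the range. This lottery is optimal in the range, and its welfare is at least $\frac13W(y^*)$.

*Approximate sampling.* Since $\frac d{dt}\ln Z_t=\mathbb E_{\nu_t}U$ and $Z_0=1$,

$$\mathrm{KL}(\nu_1)=\mathbb E_{\nu_1}U-\int_0^1\mathbb E_{\nu_t}U\,dt .$$

Draw $t$ uniformly from $[0,1]$, and draw $y\sim\nu_t$ and $y'\sim\nu_1$. Then $\hat U(y')-\hat U(y)\in[-B,B]$ is an unbiased estimate of $\mathrm{KL}(\nu_1)$. The average $X$ of $N$ independent estimates is within $1$ of its mean, except with probability $2e^{-N/(2B^2)}$.

When $X$ is within $1$ of its mean, $\frac{nm}B(D+1-X)$ lies in $[0,1]$. Its absolute value is always at most $2nm$. So a coin with this bias, clipped to $[0,1]$, implements the second branch up to an error of $O(nm\,e^{-N/(2B^2)})$.

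Now replace each of the draws from $\nu_t$ and $\nu_1$, in both branches, by the sampler of Lemma 4.6 with error $O(\zeta/N)$. For any $\zeta$, we obtain a procedure whose output distribution $\tilde\pi$ is within total variation distance $\zeta$ of $\pi$. It makes $\mathrm{poly}(n,m,d,\Lambda,\log\frac1\zeta)$ queries in expectation.

*Exact sampling.* As in [10], we remove the error by a rare exhaustive computation. Let $\Omega$ be the set of outcomes, so $|\Omega|\le(n+1)^m$. Put $\epsilon=2^{-m}$ and $\zeta=\epsilon/(3|\Omega|)$. The third branch ensures that $\pi\ge1/(3|\Omega|)$ pointwise. Therefore

$$\pi-(1-\epsilon)\tilde\pi=\epsilon\pi+(1-\epsilon)(\pi-\tilde\pi)\ge0 .$$

With probability $1-\epsilon$, sample from $\tilde\pi$. Otherwise query all $n2^m$ values, which determine both $\pi$ and $\tilde\pi$, and sample from $(\pi-(1-\epsilon)\tilde\pi)/\epsilon$. The output has distribution exactly $\pi$, and the exhaustive branch adds only $n$ queries in expectation. □

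## 4.3 The Mechanisms

We now prove Theorem 4.1. By Section 2.2, it suffices to give MIDR rules. Let $F^i$ be the multilinear extension of $v_i$, and let $(O_1,\dots,O_n)$ be an optimal allocation.

**Proof of part 1:** Let $r=\max\{3,\min\{n,(m/s)^{1/(1+\gamma)}\}\}$ and $C=2(60+\ln m)$. Take the first curve of Lemma 4.4, and define

$$P=\Big\{(q,z):\ 0\le z_{ij}\le q_i\le1,\quad\sum_iq_i\le r,\quad\sum_iz_{ij}\le1\ \text{ for all }j\Big\}.$$

The lottery $\mathcal R(q,z)$ is as follows. Its cancellation step is similar to that of [4].

1. Each bidder $i$ is independently *active* with probability $q_i$ and draws an independent shock $\tau_i$. Set $X_{ij}=x(z_{ij}/q_i,\tau_i)$ if $i$ is active, and $X_{ij}=0$ otherwise.
2. Call $i$ *safe* if $\sum_{i'\ne i}X_{i'j}\le C/2$ for every item $j$. Let $\rho_i$ be the probability of this event. A safe bidder is *served* with probability $1/(2\rho_i)$, using a fresh coin.
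3. Independently for each item $j$, give $j$ to at most one served bidder, choosing $i$ with probability $X_{ij}/C$.

We check that this is well defined. For each $j$, the variables $X_{ij}\in[0,1]$ are independent, and the mean of their sum is at most $17\sum_i(z_{ij}+q_i/r)\le34$. Hence $\mathbb E\exp(\sum_iX_{ij})\le e^{34(e-1)}\le e^{59}$. By Markov's inequality, the sum exceeds $C/2$ with probability at most $1/(em)$, so $\rho_i\ge\frac12$. If any bidder is served, then $\sum_iX_{ij}\le C/2+1\le C$ for every $j$, as the third step requires.

Bidder $i$ is served with probability exactly $\frac12$, independently of the vector $(X_{ij})_j$. The expected welfare is therefore

$$W(q,z)=\frac12\sum_iq_i\,G_i(z_i/q_i),\qquad G_i(y)=\mathbb E_\tau F^i\big(x(y,\tau)/C\big),$$

where terms with $q_i=0$ are $0$. Each $G_i$ is concave by Lemma 4.3, and hence so is its perspective $q_iG_i(z_i/q_i)$.

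The derivative of the perspective in $z_{ij}$ is $\partial_jG_i\in[0,6r\,v_i(\{j\})]$. Its derivative in $q_i$ is $G_i-y\cdot\nabla G_i$ at $y=z_i/q_i$, which has absolute value at most $6rV$. Thus $W$ is $6rV$-Lipschitz, and Lemma 4.5 applies.

With probability $\frac12$, the mechanism runs the rule given by that lemma. Otherwise it finds the best allocation in which every bundle has size at most $s$, using at most $nm^s$ queries. Both rules are MIDR.

To bound the ratio, we split the bidders as in [5]. If $r\ge n$, call all bidders *large*. Otherwise call $i$ large if $|O_i|>m/r$. In both cases there are at most $r$ large bidders. Set $q_i=1$ and $z_i=\mathbf 1_{O_i}$ for the large bidders, and set all other coordinates to $0$. This point lies in $P$, so

$$\max_PW\ \ge\ \frac{\mathbb E_\tau x(1,\tau)}{2C}\sum_{i\text{ large}}v_i(O_i)\ \ge\ \frac{r^{-\gamma}}{180\,C\ln^2r}\sum_{i\text{ large}}v_i(O_i).$$

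If some bidder is not large, then $r\ge(m/s)^{1/(1+\gamma)}$, so $m/(rs)\le r^\gamma$. The bundle $O_i$ of each such bidder splits into at most $\lceil r^\gamma\rceil$ parts of size at most $s$. By subadditivity, the best part has value at least $v_i(O_i)/\lceil r^\gamma\rceil$. The second rule collects at least the sum of these values.

The ratio is thus $O(r^\gamma\log^3m)$, and $r^\gamma=O(\min\{n^\gamma,(m/s)^\kappa\})$. □

**Proof of part 2:** Take the second curve of Lemma 4.4 with $r=\max\{3,n\}$. Let $P$ consist of all $y\in[0,1]^{n\times m}$ with $\sum_iy_{ij}\le1$ for every $j$. Draw one shock $\tau$, and independently for each item $j$, give it to bidder $i$ with probability $x(y_{ij},\tau)$. These probabilities sum to at most $\frac12(1+n/r)\le1$.

The expected welfare $W(y)=\sum_i\mathbb E_\tau F^i(x(y_i,\tau))$ is concave and $V$-Lipschitz. At $y_i=\mathbf 1_{O_i}$ it is at least $\mathbb E_\tau x(1,\tau)\sum_iv_i(O_i)$. Lemma 4.5 completes the proof. □

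# 5 Flexible Combinatorial Public Projects

**Theorem 5.1** *Consider flexible combinatorial public projects with submodular valuations.*

1. *Let $Q\ge m$, and suppose that $N=(m/\ln Q)^{1/(1+\gamma)}$ is at least $2$. For some $k$, every truthful-in-expectation mechanism that makes at most $Q$ value queries in expectation has ratio $\Omega(N^\gamma/\ln^2N)$, even with one bidder.*
2. *For all $n$ and $k\ge1$, some truthful-in-expectation mechanism has ratio $m^\kappa e^{O(\sqrt{\log m})}$ and makes $\mathrm{poly}(n,m)$ value queries in expectation.*

**Proof of part 1:** Assume that $N$ is large, and choose $L,p,\omega$ as in Section 3.3. Then $pm\ge L^5N^\gamma\ln Q\ge1$. Let $k=\lceil2pm\rceil\le3pm$, and give the bidder the valuation $\frac12\chi_T$. By (5), the expected optimum is at least $pm/4$.

Let $S$ be the output. By (1) and (2),

$$u(\chi_T)\ge u(0)+\tfrac12\mathbb E|S\cap T|,\qquad u(\omega\chi_M)\le u(0)+\omega k .$$

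By Lemma 3.2, the expected welfare is at most $4\omega pm+CL^5\ln Q=O(e^{-\gamma L}pm)$. The ratio is therefore $\Omega(e^{\gamma L})$, as before. □

**Proof of part 2:** Let $f=\sum_iv_i$. If $k\le m^\kappa$, choose the best singleton. This rule is MIDR and has ratio at most $k$.

Otherwise, take the second curve of Lemma 4.4 with $r=\max\{3,m/k\}$, so that $r^\gamma=O(m^\kappa)$. Let $P=\{y\in[0,1]^m:\sum_jy_j\le k\}$. For $y\in P$, draw $\tau$ and put $x=x(y,\tau)$. Then $\sum_jx_j\le\frac12(k+m/r)\le k$.

We use Dughmi's $k$-bounded lottery [7]. Make $k$ independent draws, each equal to item $j$ with probability $x_j/k$ and empty otherwise. Let $S_t$ be the set of items in the first $t$ draws, and output $S_k$. The polynomial $F(x)=\mathbb Ef(S_k)$ satisfies

$$F_j=\mathbb E[f(S_{k-1}\cup\{j\})-f(S_{k-1})]\in[0,V],$$

$$F_{jl}=\tfrac{k-1}k\,\mathbb E\big[f(S_{k-2}\cup\{j,l\})-f(S_{k-2}\cup\{j\})-f(S_{k-2}\cup\{l\})+f(S_{k-2})\big]\le0 .$$

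By Lemma 4.3, the expected welfare is concave in $y$. It is also $V$-Lipschitz.

Let $O$ be an optimal bundle. At $x=\mathbf 1_O$, each draw closes in expectation at least a $1/k$ fraction of the gap to $f(O)$. Hence $F(\mathbf 1_O)\ge(1-\frac1e)f(O)$. Concavity along the ray gives $F(t\mathbf 1_O)\ge t(1-\frac1e)f(O)$ for $t\in[0,1]$. The expected welfare at $y=\mathbf 1_O$ is therefore at least $(1-\frac1e)f(O)\,\mathbb E_\tau x(1,\tau)$. Lemma 4.5 completes the proof. □

# A Missing Proofs

## A.1 Proof of Lemma 4.6

We use two results of Lovász and Simonovits [16].

- **Isoperimetry.** Let $\nu$ be a log-concave probability measure on a convex body of Euclidean diameter at most $\Delta$. Partition the body into measurable sets $A_1,A_2,A_3$, with $A_1$ and $A_2$ at distance at least $t$. Then $\nu(A_3)\ge\frac{2t}\Delta\min\{\nu(A_1),\nu(A_2)\}$.
- **Mixing.** Let a lazy reversible Markov chain have stationary distribution $\nu$ and conductance at least $\Phi$. That is, for every set $A$ with $\nu(A)\le\frac12$, a step from stationarity crosses from $A$ to its complement with probability at least $\Phi\,\nu(A)$. If the initial distribution is at most $M_0\nu$, then after $t$ steps the total variation distance to $\nu$ is at most $\sqrt{M_0}(1-\Phi^2/2)^t$.

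*The chain.* Let $\nu$ be the target distribution and let $h=1/(2d\Lambda)$. From $y$, draw $c$ uniformly from $y+[-h,h]^d$. Then draw the next state from $\nu$ conditioned on $c+[-h,h]^d$. This step resamples $y$ from its conditional distribution given $c$, so it is reversible with respect to $\nu$. If $\|y_1-y_2\|_1\le h$, then the two distributions of $c$ are within total variation distance $\frac12$, and hence so are the two distributions of the next state.

Fix $A$ with $\nu(A)\le\frac12$. Let $A_1\subseteq A$ and $A_2\subseteq P\setminus A$ consist of the points that cross to the other side with probability less than $\frac14$. Let $A_3$ be the rest of $P$. Points of $A_1$ and $A_2$ are at $\ell_1$ distance more than $h$, and hence at Euclidean distance at least $h/\sqrt d$. The diameter of $P$ is at most $\sqrt d$. Isoperimetry gives

$$\nu(A_3)\ge\frac{2h}d\big(\nu(A)-\nu(A_3)\big),$$

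so $\nu(A_3)\ge\frac hd\nu(A)$. By reversibility, the flow from $A$ to its complement is at least $\nu(A_3)/8$. The lazy version of the chain therefore has conductance at least $h/(16d)$.

The uniform distribution on $P$ is at most $e^B\nu$. Starting from it, $\mathrm{poly}(d,B,\Lambda,\log\frac1\zeta)$ steps bring the distance to $\nu$ below $\zeta/2$.

*Implementing a step.* We use rejection sampling. Propose a uniform point $y'\in P\cap(c+[-h,h]^d)$. This set has positive volume almost surely, and the proposal needs no oracle calls. Since $\|y'-y\|_1\le2hd$, we have $|U(y')-U(y)|\le1$.

Let $X$ be the average of $N$ independent copies of $\hat U(y')-\hat U(y)$, clipped to $[-2,2]$. By Hoeffding's inequality,

$$\big|\mathbb EX-(U(y')-U(y))\big|\le\eta:=2Be^{-N/(2B^2)}.$$

We apply the standard Bernoulli factory for the exponential (see [8]). Toss a Poisson number of coins, with mean $4$. Each coin has bias $(X+2)/4$, for a fresh copy of $X$. Accept $y'$ if all the coins show heads, and otherwise propose again.

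The acceptance probability is $e^{\mathbb EX-2}\ge e^{-4}$, so a step makes $O(N)$ oracle calls in expectation. The density of the accepted point is within a factor $e^{\pm2\eta}$ of the required density. A polynomial $N$ makes the total error over all steps at most $\zeta/2$. □

## A.2 Proof of Lemma 4.4, Part 2

We modify the first curve so that large shocks no longer raise the probability of an item with a small share. Let $\ell=\sqrt{\ln r}>1$ and $b=\sqrt2-1$. For $\sigma\in[0,\ell]$ and $\tau\le b\ell+1$, define

$$H(t)=\int_{-\infty}^te^{z_+^2/2+z}dz,\qquad Y(\sigma)=\int_0^\sigma e^{z^2+10z}dz,\qquad\phi=-\ln\big(e^{-\sigma-\tau}+e^{-\sqrt2\sigma}\big).$$

Let $\mu(\tau)$ be proportional to $e^{\tau-(\tau+1)_+^2}$. With $Z=(2\ell+10)Y(\ell)$, set

$$y=\frac{Y(\sigma)}{Y(\ell)},\qquad x(y,\tau)=\frac{H(\phi)}{2Z}.$$

**Claim A.1** *Expression (6) is nonpositive.*

**Proof:** Put $w=\tau-b\sigma$, $p=1/(1+e^w)$ and $\bar p=1-p$. Then

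$$\phi_\tau=p,\quad\phi_\sigma=1+b\bar p\in[1,\sqrt2],\quad\phi_{\tau\tau}=-p\bar p,\quad\phi_{\sigma\tau}=bp\bar p,\quad\phi_{\sigma\sigma}\le0 .$$

The last three terms of (6) sum to at most $2b+\bar p/p\le1/p$. Since $10/\phi_\sigma\ge7$, expression (6) is at most

$$2\phi_+-\frac{2\sigma}{\phi_\sigma}+\frac{2-2(\tau+1)_+}{p}-5. \tag{8}$$

We will use the bound $-w\bar p\le1/e$, which follows from $\bar p\le e^w$, and the bound $1/t\ge2-t$ for $t>0$.

- **$\tau\ge0$.** We have $\phi_+\le\min\{\sigma+\tau,\sqrt2\sigma\}\le p(\sigma+\tau)+\bar p\sqrt2\sigma=\sigma\phi_\sigma+\tau p$. So (8) is at most
$$2\sigma\Big(\phi_\sigma-\frac1{\phi_\sigma}\Big)+2\tau\Big(p-\frac1p\Big)-5\ \le\ 4b\sigma\bar p-4\tau\bar p-5\ =\ -4w\bar p-5\ <\ 0 .$$
- **$\tau<0$.** Now $\phi_+\le\sigma$, $p\ge\frac12$ and $b\sigma\le-w$. So (8) is at most
$$2\sigma\Big(1-\frac1{\phi_\sigma}\Big)+4-5\ \le\ 2b\sigma\bar p-1\ \le\ -2w\bar p-1\ <\ 0 .\qquad\square$$

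The regularity conditions hold because $Y'\ge1$, and because $\phi_\sigma$ and $\phi_{\sigma\sigma}$ are bounded and $\phi\le\sqrt2\ell$. As $\tau\to-\infty$ we have $p\to1$ and $\mu H'(\phi)\to0$, so $J\to0$.

It remains to prove the three estimates. The bounds (7) hold with $L=1$. Since $\phi\le\sqrt2\sigma$,

$$H(\phi)\le H'(\phi)\le e^{\sigma^2+\sqrt2\sigma}\le Y'(\sigma)\le1+(2\ell+10)Y(\sigma)=1+Zy .$$

The last inequality, applied at $\sigma=\ell$, shows that $Z\ge re^{10\ell}-1\ge r$. Hence $x\le\frac12(y+\frac1r)\le1$. Also,

$$x_y=\frac{H'(\phi)\,\phi_\sigma\,Y(\ell)}{2Z\,Y'(\sigma)}\le\frac{\sqrt2}{2(2\ell+10)}\le1 .$$

Finally, take $\sigma=\ell$ and $\tau\in[b\ell,b\ell+1]$. The normalizing constant of $\mu$ is $O(1)$, so this interval has probability at least $e^{-b^2\ell^2-O(\ell)}=r^{-\gamma}e^{-O(\ell)}$. On it, $\phi\ge\sqrt2\ell-\ln2$, and (7) gives $H(\phi)\ge re^{-O(\ell)}$. Since $Z\le re^{O(\ell)}$, we conclude that $\mathbb E_\tau x(1,\tau)\ge r^{-\gamma}e^{-O(\ell)}$. □
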